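\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}

\title[Polynomial Wiener--Wintner: a short proof]{A Short Proof of the Quantitative Polynomial Wiener--Wintner Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of the variational estimates of Becker, Jamneshan, and Thiele for maximally modulated averages and singular integrals on metric measure spaces, in the full range of exponents. No form of Carleson's theorem is assumed. We reduce to the unmodulated operators by a Bessel inequality for averages over cubes, a Calder\'on--Zygmund decomposition, and a pointwise recursion.
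\end{abstract}

\maketitle

\section{Introduction}

\subsection{Wiener--Wintner theorems}
By a theorem of Wiener and Wintner \cite{WW}, the ergodic averages of an integrable function, twisted by a character, converge outside a null set that does not depend on the character. Becker, Jamneshan, and Thiele \cite{BJT} recently found a quantitative version for polynomial phases on groups. To state it, write $e(t)=e^{it}$ and, for $a\colon(0,\infty)\to\mathbb{C}$,
\[
 \|a\|_{V^r}=\sup_{J,\ 0<u_0<\dots<u_J}\Big(\sum_{j=1}^J|a(u_j)-a(u_{j-1})|^r\Big)^{1/r}.
\]

\begin{theorem}[{\cite[Theorems 1.2 and 1.5]{BJT}}]\label{t:ergodic}
Let a homogeneous Lie group $G$ with Haar measure $\mu$ act on a probability space $(Y,\nu)$, preserving $\nu$. Let $\cQ$ be the space of real measurable Leibman polynomials on $G$ of degree at most $d$. If $1<p<\infty$ and $r>2$, then
\[
 \Big\|\sup_{Q\in\cQ}\Big\|\frac1{\mu(B(0,R))}\int_{B(0,R)}f(gy)e(Q(g))\dd\mu(g)\Big\|_{V^r_R}\Big\|_{L^p_y}\le C\|f\|_p
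\]
for all $f\in L^p(Y)$, with $C=C(G,d,p,r)$. In particular, the supremum is finite almost everywhere if $f\in L^p(Y)$ for some $p\in(1,\infty]$.
\end{theorem}

The terminology is explained in Section \ref{s:lie}. Theorem \ref{t:ergodic} is a consequence of the main theorem of \cite{BJT}, which concerns metric measure spaces and also covers singular integrals. Our purpose is to give a simpler proof of that theorem.

\subsection{Main result on metric measure spaces}\label{ss:setup}

\subsubsection{Metric measure space}
Throughout, $(X,\rho)$ is a complete metric space and $\mu$ is a Borel measure on it such that, for some $c_0,D>0$,
\begin{equation}\label{e:volume}
 \mu(B(x,R))=c_0R^D,\qquad x\in X,\ R>0.
\end{equation}

\subsubsection{Modulation functions}
Let $\cQ$ be a set of continuous functions $X\to\R$. For a ball $B$ and $P,Q\in\cQ$, let
\[
 d_B(P,Q)=\sup_{x,y\in B}|(P-Q)(x)-(P-Q)(y)|.
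\]
We assume that for some $C_0>1$ and all $x$ and $R$,
\begin{equation}\label{e:doubling}
 d_{B(x,2R)}\le C_0\,d_{B(x,R)},\qquad 2\,d_{B(x,R)}\le d_{B(x,C_0R)}.
\end{equation}
These are the concentric cases of two of the five axioms for a compatible collection in \cite{BJT}. The other three will not be needed.

\subsubsection{Cancellation}
We also assume that $\cQ$ is $\varepsilon$-cancellative for some $\varepsilon>0$. This means that
\begin{equation}\label{e:vdc}
 \Big|\int_B e(P-Q)\varphi\dd\mu\Big|\le CR^D\|\varphi\|_{C^{0,1}(B)}(1+d_B(P,Q))^{-\varepsilon}
\end{equation}
whenever $P,Q\in\cQ$ and $\varphi$ is a Lipschitz function supported in a ball $B$ of radius $R$. Here $\|\varphi\|_{C^{0,1}(B)}=\sup_B|\varphi|+R\operatorname{Lip}(\varphi|_B)$.

\subsubsection{Singular integral kernels}
Let $0<\alpha\le1$. An $\alpha$-kernel is a measurable $K\colon X\times X\to\mathbb{C}$ that satisfies $|K(x,y)|\le\rho(x,y)^{-D}$ and
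\begin{equation}\label{e:smooth}
 |K(x,y)-K(x,y')|+|K(y,x)-K(y',x)|\le\frac{\rho(y,y')^\alpha}{\rho(x,y)^{D+\alpha}}
\end{equation}
for $x\ne y$ and $2\rho(y,y')\le\rho(x,y)$. We call it cancellative if $K(x,\cdot)$ and $K(\cdot,x)$ have integral zero over every annulus $B(x,R_2)\setminus B(x,R_1)$ with $0<R_1<R_2$.

\subsubsection{Statement of the main result}
For $u>0$ put
\[
 A_uF(x)=\frac1{\mu(B(x,u))}\int_{B(x,u)}F\dd\mu,
\]
\[
 S_uF(x)=\int_{\rho(x,y)>u}K(x,y)F(y)\dd\mu(y).
\]

\begin{theorem}[{\cite[Theorem 1.3]{BJT}}]\label{t:metric}
Let $1<p<\infty$, $r>2$, and $0<\alpha\le1$. Let $T_u=A_u$, or let $T_u=S_u$ for a cancellative $\alpha$-kernel $K$. Then
\[
 \cV f(x):=\sup_{Q\in\cQ}\big\|T_u(fe(Q))(x)\big\|_{V^r_u}
\]
satisfies $\|\cV f\|_p\le C\|f\|_p$ for all $f\in L^p(X)$, with $C=C(X,\cQ,p,r,\alpha)$.
\end{theorem}

\subsection{Remarks}
We compare our argument with earlier ones and indicate where its ideas come from.

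\subsubsection{Previous proofs}
For linear phases on $\R$, results of this kind go back to Lacey and Terwilleger \cite{LT} and to Oberlin, Seeger, Tao, Thiele, and Wright \cite{OSTTW}. The proof in \cite{BJT} linearizes a smoothly truncated variation and applies the generalized polynomial Carleson theorem of \cite{BDJST}. It then passes to sharp truncations, and it reaches $p\ge2$ through a sparse domination theorem of Lorist \cite{Lorist}. Most of the difficulty lies in \cite{BDJST}, a forty-page argument with tiles, antichains, and forests in the line of \cite{Fefferman,Lie,ZKpoly}.

None of these steps occurs below. Besides standard real-variable tools, we use only the weighted variational inequality for $T_u$ \emph{without} modulation. It is due in this generality to Zorin-Kranich \cite{ZK}, whose work is also an input of \cite{BJT}. Since $\sup_u|S_uF|\le\|S_uF\|_{V^r_u}$, our argument includes a proof of the Carleson--Hunt theorem \cite{Carleson,Hunt} and of Lie's polynomial extension \cite{Lie}.

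\subsubsection{The method}
Let $f$ be bounded and let $\eta$ be small. The cubes $I$ and phases $Q$ for which the average of $fe(Q)$ over $I$ exceeds $\eta$ are all accounted for by a list of cubes and phases of total measure $O(\eta^{-2})$. For one fixed phase, the scales well above all such cubes contribute $O(\eta^\gamma)$ to the variation, in every normalized $L^q$ norm with $q$ large. The exponent $\gamma>0$ does not depend on $q$. For large $q$, the gain $\eta^{\gamma q}$ therefore pays for a sum over the whole list, and no orthogonality between singular integrals with different phases is needed.

\subsubsection{Origin of the ideas}
Selecting large local Fourier coefficients at a geometric sequence of thresholds, and repeatedly replacing a frequency by a selected one nearby, is Carleson's original strategy \cite{Carleson}. Its use for functions of restricted type is due to Hunt \cite{Hunt}. That coefficients of single tiles can control whole trees is well known in the Walsh model; see \cite{Demeter} for an account of that model.

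The closest earlier work is Di Plinio's recent proof of Carleson's theorem in UMD spaces \cite{DiPlinio}. He shows, for linear phases on $\R$, that a packing bound for single tiles suffices, using pointwise estimates and a phase-space projection bounded by single tile sizes. Lemma \ref{l:packing} is an analogue of his packing property, and the good part of our Calder\'on--Zygmund decomposition takes the place of his projection. Cutting a family of cubes into layers of bounded overlap is a device familiar from \cite{Fefferman,Lie,ZKpoly}. What we add is a way to run the whole argument with plain averages over cubes. This makes frequency localization and model sums unnecessary, and it treats general phases, sharp truncations, and all $p$ at once.

\subsection{Structure of the paper}
Section \ref{s:prelim} collects the results we quote. Section \ref{s:one} treats a single modulation, and Section \ref{s:packing} counts large averages. The two are combined in Section \ref{s:proof} to prove Theorem \ref{t:metric}. For completeness, Section \ref{s:lie} and Appendix \ref{s:transference} deduce Theorem \ref{t:ergodic}, along the same lines as \cite{BJT}.

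\section{Preliminaries}\label{s:prelim}

Fix $p$, $r$, $\alpha$, and $T_u$ as in Theorem \ref{t:metric}. Choose $\theta\in(0,1)$ and then $\gamma$ and $q<\infty$ with
\begin{equation}\label{e:parameters}
 \theta r>2,\quad \theta^2p>1,\quad \gamma=\frac{\alpha(1-\theta)}2,\quad q>\max\Big\{p,\frac{D+2}{\gamma}\Big\}.
\end{equation}
Then $q>1/(1-\theta)$, that is, $\theta q'<1$. Constants, including those implicit in $\lesssim$, may depend on $X$, $\cQ$, and these exponents. We write $\langle F\rangle_I$ for the average of $F$ over $I$, and $M$ for the uncentered Hardy--Littlewood maximal operator.

Iterating \eqref{e:doubling}, we find $N$ such that
\begin{equation}\label{e:growth}
 (s/t)^{1/N}d_{B(x,t)}\lesssim d_{B(x,s)}\lesssim(s/t)^Nd_{B(x,t)},\qquad 0<t\le s.
\end{equation}

\subsection{Dyadic cubes}
Christ \cite[Theorem 11]{Christ} constructed families $\mathcal{D}_k$, $k\in\mathbb{Z}$, of open sets, called cubes, with the following properties for some $\kappa>1$ and $\beta>0$. Each $\mathcal{D}_k$ consists of disjoint sets covering almost all of $X$. Each $I\in\mathcal{D}_k$ lies in a cube of $\mathcal{D}_{k+1}$, its parent. With $\ell(I)=C\kappa^k$, we have $\operatorname{diam}I\le\ell(I)$, $\mu(I)\gtrsim\ell(I)^D$, and
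\begin{equation}\label{e:boundary}
 \mu\{y\in I:\rho(y,X\setminus I)\le t\ell(I)\}\lesssim t^\beta\mu(I),\qquad t>0.
\end{equation}
A cube remembers its generation, and $I\subset J$ is understood to include $\ell(I)\le\ell(J)$. We fix a point $c_I$ in each cube $I$.

\subsection{Variation over a range of scales}
For $a,b\in[0,\infty]$, let $V^r_{a,b}F(x)$ be the $r$-variation of $u\mapsto T_uF(x)$ on $[a,b]\cap(0,\infty)$. It is zero if $a\ge b$. The same notation is used with other exponents; $V^\infty_{a,b}$ is the supremum of the single increments. For all $a,b,c$,
\begin{gather}
 V^r_{a,c}F\le V^r_{a,b}F+V^r_{b,c}F,\label{e:split}\\
 V^r_{a,b}F\le(V^{\theta r}_{a,b}F)^\theta\,(V^\infty_{a,b}F)^{1-\theta}.\label{e:convex}
\end{gather}
Spheres are null sets by \eqref{e:volume}. Thus $V^r_{0,R}F(x)$ depends only on the restriction of $F$ to $B(x,R)$. Moreover,
\begin{equation}\label{e:onescale}
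 V^1_{t/2,t}F(x)\lesssim t^{-D}\int_{B(x,t)}|F|\dd\mu.
\end{equation}
For $S_u$ this follows from the size of $K$. For $A_u$ it follows from the product rule for the total variation of $u^{-D}\cdot\int_{B(x,u)}F$. Finally, $T_uF(x)-T_vF(x)$ is continuous in $(u,v,x)$ by dominated convergence, so all functions that we integrate below are measurable.

\subsection{The unmodulated estimate}
The following theorem extends inequalities of Bourgain \cite{Bourgain} and of Campbell, Jones, Reinhold, and Wierdl \cite{CJRW}.

\begin{theorem}[Zorin-Kranich \cite{ZK}]\label{t:zk}
Let $r_0>2$ and $1<q<\infty$. If $w$ is a weight with $\langle w\rangle_B\langle w^{1-q'}\rangle_B^{q-1}\le A$ for all balls $B$, then
\[
 \|V^{r_0}_{0,\infty}F\|_{L^q(w)}\le C(X,\alpha,r_0,q,A)\,\|F\|_{L^q(w)}.
\]
\end{theorem}

See Theorems 1.3 and 1.8 of \cite{ZK} and the corollaries that follow them. They require that balls have small boundaries and that $\rho$ is H\"older continuous. Both hold here, by \eqref{e:volume} and the triangle inequality.

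We need only $w=1$ and $w=(MF)^{-\theta q}$ with $0\ne F\in L^\infty$. In the second case $w^{1-q'}=(MF)^{\theta q'}$. Since $\theta q'<1$, the Coifman--Rochberg inequality \cite{CR} gives
\[
 \langle(MF)^{\theta q'}\rangle_B\lesssim\inf_B\,(MF)^{\theta q'}.
\]
(As in $\R^n$, apply Kolmogorov's inequality to $F\one_{3B}$, and note that $M(F\one_{X\setminus3B})\lesssim\inf_BMF$ on $B$.) Hence this weight is admissible, with $A$ independent of $F$.

\section{Calder\'on--Zygmund decomposition: A single modulation}\label{s:one}

Let $0<\eta\le1/2$, and let $F\ne0$ satisfy $|F|\le\one_E$ with $\mu(E)<\infty$. Call a cube $I$ \emph{$\eta$-large for $F$} if
\[
 |\langle F\rangle_I|>\eta.
\]
Note that the absolute value is outside the average. Large cubes have measure at most $\mu(E)/\eta$, so their side lengths are bounded. Let $\cJ$ be the family of maximal cubes among the parents of large cubes, and define
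\begin{equation}\label{e:tau}
 \tau_\eta F(x)=\max\{\ell(J)/\eta:\ J\in\cJ,\ \rho(x,J)\le\ell(J)/\eta\},
\end{equation}
with $\max\emptyset=0$. We show that the scales above $\tau_\eta F(x)$ contribute little.

\begin{prop}\label{p:one}
Write $\tau=\tau_\eta F$. If $0<u<v<\infty$ and $u\ge\tau(x)$, then
\begin{equation}\label{e:few}
 V^r_{u,v}F(x)\lesssim\eta^\gamma\log(2v/u)\,MF(x)^{\theta^2}.
\end{equation}
If $B$ is a ball of radius $R$, then
\begin{equation}\label{e:many}
 \int_B\Big(\frac{V^r_{\tau(x),R}F(x)}{MF(x)^{\theta^2}}\Big)^q\dd\mu(x)\lesssim\eta^{\gamma q}\mu(B).
\end{equation}
\end{prop}

\begin{proof}
The cubes of $\cJ$ are disjoint. Write $F=g+h$, where $g=\langle F\rangle_J$ on each $J\in\cJ$ and $g=F$ elsewhere. By maximality, no $J\in\cJ$ is large. A point outside $\bigcup\cJ$ lies in no large cube. Hence, using Lebesgue's differentiation theorem,
\[
 |g|\le\eta\quad\text{almost everywhere}.
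\]
The function $h$ is bounded by $2$, vanishes outside $\bigcup\cJ$, and has integral zero on each $J\in\cJ$. Put $\lambda(y)=\ell(J)$ for $y\in J\in\cJ$ and $\lambda(y)=0$ elsewhere. By \eqref{e:tau},
\begin{equation}\label{e:small}
 \lambda(y)\le\eta\max\{\tau(x),\rho(x,y)\},\qquad x,y\in X.
\end{equation}

We claim that for $0<u<v<\infty$ with $u\ge\tau(x)$,
\begin{equation}\label{e:bad}
 |T_uh(x)-T_vh(x)|\lesssim\eta+\int_{u<\rho(x,y)<v}\frac{\lambda(y)^\alpha}{\rho(x,y)^{D+\alpha}}\dd\mu(y).
\end{equation}
Suppose that $J\in\cJ$ meets both $\{\rho(x,\cdot)\le u\}$ and $\{\rho(x,\cdot)\ge u\}$. Then $\ell(J)\le\eta u$ by \eqref{e:small}. So $J$ lies in the annulus $\{|\rho(x,\cdot)-u|\le\eta u\}$, which has measure $O(\eta u^D)$. The kernel of $T_u-T_v$ is $O(u^{-D})$ on this annulus, so all such cubes together contribute $O(\eta)$. The same bound holds for the cubes that straddle the radius $v$. For averages, the remaining cubes contribute nothing. For singular integrals, only those contained in $\{u<\rho(x,\cdot)<v\}$ contribute. On such a cube we may replace $K(x,y)$ by $K(x,y)-K(x,c_J)$, and \eqref{e:smooth} applies because of \eqref{e:small}. This proves \eqref{e:bad}.

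We now prove \eqref{e:few}. In the integral in \eqref{e:bad} we have $\lambda(y)\le\eta\rho(x,y)$. Using this for $h$, and \eqref{e:onescale} for $g$, we obtain
\[
 V^\infty_{u,v}F(x)\lesssim\eta^\alpha\log(2v/u).
\]
Also $V^{\theta r}_{u,v}F(x)\le V^1_{u,v}F(x)\lesssim\log(2v/u)MF(x)$ by \eqref{e:onescale}. Since $MF\le1$, inequality \eqref{e:convex} gives \eqref{e:few}.

We turn to \eqref{e:many}. For $x\in B$, \eqref{e:small} and \eqref{e:bad} yield
\[
 V^\infty_{\tau(x),R}F(x)\lesssim V^r_{0,\infty}(g\one_{2B})(x)+\eta+\eta^{\alpha/2}\mathcal{M}(x),
\]
where $\mathcal{M}$ is the Marcinkiewicz integral
\[
 \mathcal{M}(x)=\int_{2B}\one_{\rho(x,y)>\lambda(y)}\frac{\lambda(y)^{\alpha/2}}{\rho(x,y)^{D+\alpha/2}}\dd\mu(y).
\]
For $\phi\ge0$, we integrate first in $x$, over dyadic annuli around $y$, to get
\[
 \int\mathcal{M}\phi\dd\mu\lesssim\int_{2B}M\phi\dd\mu\lesssim\mu(B)^{1/q}\|\phi\|_{q'}.
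\]
So $\|\mathcal{M}\|_q\lesssim\mu(B)^{1/q}$. Applying Theorem \ref{t:zk} with $w=1$ to $g\one_{2B}$, we conclude that
\begin{equation}\label{e:gain}
 \int_B\big(V^\infty_{\tau(x),R}F(x)\big)^q\dd\mu(x)\lesssim\eta^{\alpha q/2}\mu(B).
\end{equation}
Next we apply Theorem \ref{t:zk} with $w=(MF)^{-\theta q}$ to $F\one_{2B}$. Since $|F|\le(MF)^\theta$ almost everywhere,
\begin{equation}\label{e:noloss}
 \int_B\Big(\frac{V^{\theta r}_{0,R}F}{(MF)^\theta}\Big)^q\dd\mu\lesssim\int_{2B}\Big(\frac{|F|}{(MF)^\theta}\Big)^q\dd\mu\lesssim\mu(B).
\end{equation}
By \eqref{e:convex} and H\"older's inequality, the left side of \eqref{e:many} is at most the product of \eqref{e:noloss} to the power $\theta$ and \eqref{e:gain} to the power $1-\theta$.
\end{proof}

\section{Bessel's inequality: Counting large averages}\label{s:packing}

The next lemma is the only place where we use orthogonality between different phases, and the only place where we use \eqref{e:vdc}.

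\begin{lemma}\label{l:packing}
Let $|f|\le\one_E$ with $\mu(E)<\infty$, and let $n\ge1$. There is a countable set $\cT_n$ of pairs $(I,P)$, with $I$ a cube and $P\in\cQ$, such that
\begin{equation}\label{e:packing}
 \sum_{(I,P)\in\cT_n}\mu(I)\le4^{n+1}\mu(E)
\end{equation}
and the following holds. If $Q\in\cQ$ and $I'$ is $2^{-n}$-large for $fe(Q)$, then some $(I,P)\in\cT_n$ satisfies
\begin{equation}\label{e:close}
 I'\subset I,\qquad d_{B(c_{I'},2\ell(I'))}(P,Q)\lesssim2^{Cn}.
\end{equation}
\end{lemma}

\begin{proof}
Put $\eta=2^{-n}$ and $H=4\eta^{-2}$. Call a pair $(I,Q)$ large if $I$ is $\eta$-large for $fe(Q)$. Say that $(I,P)$ \emph{covers} $(I',Q)$ if
\[
 I'\subset I\quad\text{and}\quad|\langle e(P-Q)\rangle_{I'}|>1/H.
\]
Every pair covers itself. Consider a finite sequence of large pairs $(I_j,Q_j)$, with $\ell(I_j)$ nonincreasing, in which no pair is covered by an earlier one. We claim that $\sum_j\mu(I_j)\le H\mu(E)$.

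Let the depth of $j$ be the number of $i\le j$ with $I_j\subset I_i$. The indices of the cubes containing a given point have depths $1,2,3,\dots$ in this order. For $k\ge0$, let $L_k$ be the set of indices with depth in $(kH,(k+1)H]$, and put
\[
 N_k=\sum_{j\in L_k}\one_{I_j},\qquad m_k=\int N_k\dd\mu,\qquad U_k=\Big\{\sum_j\one_{I_j}>kH\Big\}.
\]
Then $H\one_{U_{k+1}}\le N_k\le H\one_{U_k}$. Choose unimodular numbers $z_j$ with $z_j\langle fe(Q_j)\rangle_{I_j}>\eta$, and let $\Phi_k=\sum_{j\in L_k}z_j\one_{I_j}e(Q_j)$. The inner product of the terms with indices $i\ne j$ is at most $\mu(I_i\cap I_j)/H$ in absolute value. Therefore
\[
 \|\Phi_k\|_2^2\le m_k+H^{-1}\int N_k^2\dd\mu\le2m_k,
\]
and by Cauchy--Schwarz
\[
 \eta m_k\le\int f\Phi_k\dd\mu\le\mu(E\cap U_k)^{1/2}(2m_k)^{1/2}.
\]
Thus $m_k\le\frac H2\mu(E\cap U_k)$. It follows that $m_0\le\frac H2\mu(E)$ and $m_{k+1}\le\frac H2\mu(U_{k+1})\le\frac12m_k$. Summing over $k$ proves the claim.

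Now go through the generations in decreasing order, starting from the highest one that contains a large pair. In each generation, keep selecting large pairs that are not covered by a pair already selected, until none is left. By the claim, this takes finitely many steps per generation, and the set $\cT_n$ of all selected pairs satisfies \eqref{e:packing}. Every large pair $(I',Q)$ is covered by some $(I,P)\in\cT_n$.

It remains to bound the distance $\Delta$ that appears in \eqref{e:close}. For $0<t\le1$, apply \eqref{e:vdc} to $\varphi=\min\{1,\rho(\cdot,X\setminus I')/(t\ell(I'))\}$, and estimate $\one_{I'}-\varphi$ by \eqref{e:boundary}. This gives
\[
 1/H<|\langle e(P-Q)\rangle_{I'}|\lesssim t^\beta+t^{-1}(1+\Delta)^{-\varepsilon}.
\]
Taking $t=(1+\Delta)^{-\varepsilon/(1+\beta)}$, we obtain $\Delta\lesssim H^{(1+\beta)/(\varepsilon\beta)}$.
\end{proof}

\section{Change of phase: Proof of Theorem \ref{t:metric}}\label{s:proof}

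Assume first that $f\ne0$ and $|f|\le\frac12\one_E$ with $\mu(E)<\infty$. Write $f_Q=fe(Q)$, and note that $Mf_Q=Mf\le1$. For $n\ge1$ define
\[
 \tau_n(x,Q)=\tau_{2^{-n}}f_Q(x),\qquad W_n(x)=\sup_{Q\in\cQ}V^r_{0,\tau_n(x,Q)}f_Q(x).
\]
No cube is $\frac12$-large, so $W_1=0$. On the other hand, for each $Q$ some cube $I$ has $\langle f_Q\rangle_I\ne0$, and then $\tau_n(x,Q)\ge2^n\ell(I)$ for all sufficiently large $n$. So $\tau_n(x,Q)\to\infty$ for every $x$ and $Q$, and
\begin{equation}\label{e:limit}
 \cV f\le\sup_nW_n.
\end{equation}

\subsection{The recursion}
Fix $n\ge1$, and let $\cT_{n+1}$ be given by Lemma \ref{l:packing}. For $(I,P)\in\cT_{n+1}$, put $R_I=5\kappa2^n\ell(I)$ and $B_I=B(c_I,R_I)$. Let
\[
 G_n(x)=\sup_{(I,P)\in\cT_{n+1}}\one_{B_I}(x)\Big(n2^{-\gamma n}+\frac{V^r_{\tau_n(x,P),R_I}f_P(x)}{Mf(x)^{\theta^2}}\Big),
\]
with $G_n=0$ if $\cT_{n+1}$ is empty.

\begin{lemma}\label{l:recursion}
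At every point of $X$,
\begin{equation}\label{e:recursion}
 W_{n+1}\le W_n+C(Mf)^{\theta^2}G_n.
\end{equation}
\end{lemma}

\begin{proof}
Fix $x$ and $Q$, and write $\eta=2^{-n}$ and $s=\tau_{n+1}(x,Q)$. We must bound $V^r_{0,s}f_Q(x)$ by the right side of \eqref{e:recursion}, and we may assume $s>0$.

By \eqref{e:tau}, there is a cube $I'$ that is $\eta/2$-large for $f_Q$ and whose parent $J$ satisfies $\ell(J)=\eta s/2$ and $\rho(x,J)\le s$. In particular,
\[
 s=2\kappa2^n\ell(I'),\qquad\rho(x,c_{I'})\le2s.
\]
Lemma \ref{l:packing} provides a pair $(I,P)\in\cT_{n+1}$ for $I'$ and $Q$. Since $I'\subset I$, we have $s\le R_I$ and $\rho(x,c_I)\le2s+\ell(I)<R_I$, so that $x\in B_I$. Since $B(x,s)\subset B(c_{I'},3s)$, it follows from \eqref{e:close} and the upper bound in \eqref{e:growth} that $d_{B(x,s)}(P,Q)\lesssim\eta^{-C}$. Put $t=\eta^Ls$, where $L$ is a sufficiently large constant. The lower bound in \eqref{e:growth} then gives
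\begin{equation}\label{e:veryclose}
 d_{B(x,2^{-k}t)}(P,Q)\lesssim2^{-k/N}\eta,\qquad k\ge0.
\end{equation}

Below the scale $t$ we can therefore replace $Q$ by $P$. Indeed, on any ball $B$ containing $x$,
\[
 |f_Q-e(Q(x)-P(x))f_P|\le d_B(P,Q)\,|f|.
\]
We apply \eqref{e:onescale} to this difference at the scales $2^{-k}t$ and sum using \eqref{e:veryclose}. Then we split the variation of $f_P$ at $\tau_n(x,P)$ by \eqref{e:split}. The result is
\begin{align*}
 V^r_{0,t}f_Q(x)&\le V^r_{0,t}f_P(x)+C\eta Mf(x)\\
 &\le W_n(x)+V^r_{\tau_n(x,P),R_I}f_P(x)+C\eta Mf(x)\\
 &\le W_n(x)+CMf(x)^{\theta^2}G_n(x).
\end{align*}
By the definition of $W_n$, the final bound also holds for $V^r_{0,\tau_n(x,Q)}f_Q(x)$. So it holds for $V^r_{0,u}f_Q(x)$, where $u=\max\{t,\tau_n(x,Q)\}$.

If $u\ge s$, we are done. Otherwise $1<s/u\le2^{Ln}$ and $u\ge\tau_n(x,Q)$, so \eqref{e:few} gives
\[
 V^r_{u,s}f_Q(x)\lesssim n2^{-\gamma n}Mf(x)^{\theta^2}\le Mf(x)^{\theta^2}G_n(x).
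\]
One more application of \eqref{e:split} finishes the proof.
\end{proof}

\subsection{Summation}
We bound the supremum in $G_n^q$ by a sum and apply \eqref{e:many} to each term. By \eqref{e:packing},
\[
 \|G_n\|_q^q\lesssim n^q2^{-\gamma qn}\sum_{(I,P)\in\cT_{n+1}}2^{Dn}\mu(I)\lesssim n^q2^{-(\gamma q-D-2)n}\mu(E).
\]
By the choice of $q$ in \eqref{e:parameters}, it follows that $\sum_n\|G_n\|_q\lesssim\mu(E)^{1/q}$. From \eqref{e:limit}, \eqref{e:recursion}, and $W_1=0$ we have
\[
 \cV f\lesssim(Mf)^{\theta^2}\sum_{n\ge1}G_n.
\]
Define $\tilde p\in(p,\infty)$ by $1/p=1/\tilde p+1/q$. Then $\theta^2\tilde p>1$, so H\"older's inequality and the maximal theorem give
\[
 \|\cV f\|_p\lesssim\|(M\one_E)^{\theta^2}\|_{\tilde p}\;\mu(E)^{1/q}\lesssim\mu(E)^{1/p}.
\]

Since $p$ was arbitrary, the sublinear operator $\cV$ is of restricted type $(p,p)$ for every $p\in(1,\infty)$. By the Marcinkiewicz interpolation theorem in its restricted form \cite[Theorem 1.4.19]{Grafakos}, $\|\cV f\|_p\lesssim\|f\|_p$ for all these $p$ and all simple $f\in L^p$. For general $f\in L^p$, take simple $f_k\to f$ in $L^p$. The kernel of $T_u$ at any point $x$ lies in $L^{p'}$, so $T_u(f_ke(Q))(x)\to T_u(fe(Q))(x)$ for all $u$, $Q$, and $x$. Hence $\cV f\le\liminf_k\cV f_k$, and Fatou's lemma completes the proof of Theorem \ref{t:metric}.\qed

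\section{Specialization to homogeneous Lie groups}\label{s:lie}

In exponential coordinates, a homogeneous Lie group $G$ is $\R^n$ with a polynomial group law $\circ$ for which the dilations
\[
 \delta_Rx=(R^{\sigma_1}x_1,\dots,R^{\sigma_n}x_n),\qquad1\le\sigma_1\le\dots\le\sigma_n,
\]
are automorphisms. Lebesgue measure $\mu$ is a two-sided Haar measure. As in \cite{BJT}, we use the metric $\rho$ of Hebisch and Sikora \cite{HS}. It is right invariant and homogeneous under the dilations, and its unit ball is a Euclidean ball. Thus \eqref{e:volume} holds with $D=\sum_i\sigma_i$.

A function $Q\colon G\to\R$ is a Leibman polynomial of degree at most $d$ if it is annihilated by every product of $d+1$ difference operators $Q\mapsto Q(\cdot\circ g^{-1})-Q$. The space $\cQ$ of measurable such functions is invariant under right translations and dilations. Its elements are continuous \cite{MS}, and hence are ordinary polynomials on $\R^n$ of degree at most some $m=m(G,d)$ \cite{ALD}.

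\begin{lemma}\label{l:lie}
The space $\cQ$ satisfies \eqref{e:doubling} and \eqref{e:vdc}.
\end{lemma}

\begin{proof}
By right invariance it suffices to consider balls centered at $0$. Write $P-Q=\sum_\omega a_\omega x^\omega$. All norms on the polynomials of degree at most $m$ modulo constants are equivalent. After a dilation, this gives
\[
 d_{B(0,R)}(P,Q)\sim\sum_{\omega\ne0}|a_\omega|R^{\sigma\cdot\omega}.
\]
Since $1\le\sigma\cdot\omega\le m\sigma_n$, we obtain \eqref{e:doubling} for large $C_0$.

For \eqref{e:vdc} we may assume $B=B(0,1)$ and $\|\varphi\|_{C^{0,1}(B)}=1$. On bounded sets,
\[
 \rho(x,y)\lesssim|x\circ y^{-1}|^{1/\sigma_n}\lesssim|x-y|^{1/\sigma_n}.
\]
So $\varphi$ is $1/\sigma_n$-H\"older on $\R^n$ in the Euclidean sense, with bounded norm. Mollifying at scale $t\le1$ gives $\psi$ with $\|\varphi-\psi\|_\infty\lesssim t^{1/\sigma_n}$ and $\|\psi\|_{C^1}\lesssim t^{-1}$. Van der Corput's lemma for polynomial phases \cite[Proposition 2.1]{SW} states that
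\[
 \Big|\int_Be(P-Q)\psi\dd\mu\Big|\lesssim\Big(1+\sum_{\omega\ne0}|a_\omega|\Big)^{-1/m}\|\psi\|_{C^1}.
\]
The choice $t=(1+d_B(P,Q))^{-1/(2m)}$ gives \eqref{e:vdc} with $\varepsilon=1/(2m\sigma_n)$.
\end{proof}

\appendix

\section{Transference}\label{s:transference}

We deduce Theorem \ref{t:ergodic} by Calder\'on's argument \cite{Calderon}. By Lemma \ref{l:lie}, Theorem \ref{t:metric} applies to the averages on $G$. Let $\cV$ be the resulting operator. For $L>0$, let $\cV_Lf(y)$ be the supremum in Theorem \ref{t:ergodic} with the radii restricted to $(0,L]$. It is measurable, because for almost every $y$ the averages are continuous in $R$ and in the coefficients of $Q$.

For $S>0$ put $F_y(a)=f(ay)\one_{B(0,S+L)}(a)$. If $a\in B(0,S)$ and $R\le L$, then $B(0,R)\circ a=B(a,R)\subset B(0,S+L)$. Therefore
\[
 \frac1{\mu(B(0,R))}\int_{B(0,R)}f(gay)e(Q(g))\dd\mu(g)=A_R\big(F_y\,e(Q(\cdot\circ a^{-1}))\big)(a).
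\]
Since $Q(\cdot\circ a^{-1})\in\cQ$, this shows $\cV_Lf(ay)\le\cV F_y(a)$. Integrating $p$-th powers over $a\in B(0,S)$ and $y\in Y$, we get
\[
 \mu(B(0,S))\|\cV_Lf\|_p^p\le C^p\int_Y\|F_y\|_p^p\dd\nu(y)=C^p\mu(B(0,S+L))\|f\|_p^p.
\]
Let $S\to\infty$ and then $L\to\infty$. This proves the inequality in Theorem \ref{t:ergodic}. The statement for $p=\infty$ follows from $L^\infty(Y)\subset L^2(Y)$.

\end{document}
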